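# Signed sparse convolution in O(t log t) time by bit-level aliasing and peeling

Claude

*Autonomous unpublished manuscript*

## Abstract

Let two integer vectors of length $N$, and their convolution, each have at most $t$ non-zero entries. The convolution is known to be computable in $O(t\log t)$ time when the entries are nonnegative, and also when $N\le t^{1.99}$. For arbitrary signs and lengths, the best bounds we know of are of order $t\log^2t$. Bringmann, Fischer and Nakos, and later Jin and Xu, asked whether this can be improved.

We show that $O(t\log t+\mathrm{polylog}(N\Delta))$ expected time suffices for all signs, all lengths and all entry bounds $\Delta$. More precisely, we reduce the problem to dense integer multiplication on $O(t)$ words, with overhead $O(t\log\log t)$. The algorithm adapts the aliasing-and-peeling design that Pawar and Ramchandran introduced for the sparse DFT. The new step is to alias terms onto the individual *bit positions* of one integer modulo $2^p-1$.

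## I. Introduction

The FFT convolves two dense vectors of length $N$, or equivalently multiplies two polynomials, in $O(N\log N)$ time. In computer algebra and pattern matching, the polynomials often have enormous degree and only $t$ terms. The natural target is then $O(t\log t)$, the cost of a dense instance of the same size.

Cancellation makes this target hard to reach. With $Y=X^{2k}$, consider

$$A=(1+X+\dots+X^{k-1})(1-Y),\qquad B=(1+Y+\dots+Y^{k-1})(1-X).$$

The exponents of $A$ and $B$ have at least $k^2$ distinct pairwise sums, yet $AB=(1-X^k)(1-Y^k)$ has four terms. An output-sensitive algorithm must compress its inputs in a way that preserves such cancellations.

Reduction modulo $X^p-1$ preserves them. However, two exponents can agree modulo a random prime $p\approx Q$ with probability about $(\log N)/Q$. The usual analysis therefore asks for $t\log N$ bins, each holding a machine word, and the FFT on these bins costs a second logarithm.

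We start from the R-FFAST architecture of Pawar and Ramchandran [1], [2]. Its front-end aliases a sparse spectrum into bins. Its back-end recognizes bins that contain a single coefficient, decodes them and peels them off. We keep this design and change the aliasing map to

$$F\longmapsto F(2^\sigma)\bmod(2^p-1),$$

where $p$ is a random prime and $\sigma$ is a random residue modulo $p$. This ring homomorphism writes the coefficient of $X^e$ into a circular string of $p$ bits, starting at position $\sigma e\bmod p$. We can now take $p\approx t\log(N\Delta)$, which is large enough for prime hashing, while the string occupies only $O(t)$ words. The multiplier $\sigma$ keeps the coefficients from overlapping.

The algorithm is Monte Carlo, its time bound holds in expectation, and it concerns integer coefficients. We have not optimized constants, and we report no experiments.

Section II fixes the model, Section III states the results, and Section IV discusses earlier work. Section V gives an example. Section VI explains how one term is read from a window of bits. Sections VII and VIII describe the front-end and the back-end. The proofs are in the appendices.

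## II. Input model and problem formulation

For $F=\sum_e c_eX^e\in\mathbb Z[X]$, let $\|F\|_0$ be the number of terms and let $\|F\|_1=\sum_e|c_e|$. The *height* of $F$ is $\max_e|c_e|$. We write $\partial F=\sum_e ec_eX^e$. Polynomials are stored as lists of terms in any order.

We are given non-zero $A,B\in\mathbb Z[X]$ of degree less than $N$ and height at most $\Delta$, and must output $AB$. The number

$$t=\max\{\|A\|_0,\|B\|_0,\|AB\|_0\}$$

is not given. The product has degree less than $n=2N$ and height at most $H=N\Delta^2$. Put

$$b=\lceil\log_2(8n^2H)\rceil=\Theta(\log(2N\Delta)).$$

We make the following assumptions on the machine.

- As in [3], [4], it is a word RAM with word size $\Omega(b)$. Arithmetic, division, shifts, Boolean operations and random choices on $O(b)$-bit integers take constant time.
- A *digit* means $b$ bits. Two $m$-digit integers, $m\le2^{O(b)}$, can be multiplied without error in time $\mathsf M(m)$.
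- The ratio $\mathsf M(m)/m\ge1$ is nondecreasing, and $\mathsf M(2m)\le4\mathsf M(m)$.

A fixed-point complex FFT gives $\mathsf M(m)=O(m\log m)$, after a single precomputation of time $b^{O(1)}$ [14], [15, §4.3.3].

## III. Main results

**Theorem III.1.** There is a randomized algorithm for the problem of Section II with the following properties on every input.

- **Reduction:** Its expected running time is $O\big(\mathsf M(t+b)+(t+b)\log\log(t+b)\big)$.
- **Computational complexity:** With FFT multiplication, its expected running time is $O(t\log t+\mathrm{polylog}(N\Delta))$.
- **Probability of success:** It outputs $AB$ with probability at least $1-1/(10t)$.

*Proof.* See Appendix F.

**Remark III.2.** A reduction in the other direction is immediate. To multiply two $m$-digit integers, convolve their digit sequences and propagate the carries. Thus, up to the additive terms above, signed sparse convolution and dense integer multiplication have the same randomized complexity.

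The decoder also solves sparse interpolation.

**Theorem III.3.** Let $n\ge2$ and $H\ge1$, define $b$ as above, and let $b\le T\le2^{O(b)}$. Suppose a straight-line program with $L$ additions, subtractions and multiplications computes $f\in\mathbb Z[X]$ from $X$ and $b$-bit constants. If $f$ has degree less than $n$, height at most $H$ and at most $T$ terms, then it can be recovered with probability at least $7/8$ in expected time

$$O(L\,\mathsf M(T)+T\log\log T).$$

The intermediate polynomials may have any degree, height and number of terms.

*Proof.* See Appendix F.

## IV. Related work

For nonnegative inputs, Cole and Hariharan [5] obtained expected time $O(t\log^2N)$. Bringmann, Fischer and Nakos [3] reduced this to $O(t\log t+\mathrm{polylog}(N\Delta))$, through a reduction to dense convolution. Jin and Xu [4] achieved $O(t\log t)$ with a Las Vegas algorithm. The method of [3] uses hash functions that are additive only up to a carry. A carry can send two cancelling products to different bins, which is one reason why nonnegativity is needed there.

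For signed inputs, Arnold and Roche [6] gave an algorithm that is nearly linear in the number of pairwise sums of exponents. Nakos [7] obtained a bound nearly linear in $t$ itself. Giorgi, Grenet and Perret du Cray [8] studied the bit complexity, and van der Hoeven [9] proposed a peeling algorithm with a heuristic analysis.

The closest earlier result is in [4]. Jin and Xu note that all previous approaches to the signed problem need $\Omega(t\log^2t)$ time, and that [3] left an improvement open. Using the large sieve, they obtain $O(t\log t)$ time when $N\le t^{1.99}$. Theorem III.1 removes the restriction on $N$. It also extends the reduction of [3] to signed inputs.

We state the bound in terms of $\mathsf M$ so that it inherits any improvement in dense multiplication. A power saving in the logarithmic factor of the FFT has recently been announced for exact complex arithmetic [20]. That is a different model, and we do not use it.

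Several of our ingredients are borrowed:

- The classification into zero-ton, singleton and multi-ton bins, and the peeling decoder, follow [1], [2].
- Reading an exponent from a derivative is due to Huang [10]. Interpolation of straight-line programs by cyclic reduction goes back to Garg and Schost [19].
- Random dilation of exponents appears in sparse Fourier algorithms [11] and in randomized Kronecker substitution [13].
- Shrinking the sketch from round to round is standard in sparse recovery [11], [12].
- Using $2$ as a root of unity is classical [14]. Indyk [16] used bit packing to save a logarithm in Boolean convolution.
- The final correctness test is a version of the product verification in [8].

To our knowledge, the new ingredient is the placement of whole coefficients at random, unaligned bit offsets, together with a decoder for the resulting integer.

## V. The architecture and algorithm on an example

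Take $A=X+X^3+X^5$ and $B=3X-3X^3$, so that $AB=3X^2-3X^8$. Choose $p=31$ and $\sigma=7$. Modulo $2^{31}-1$,

$$A(2^7)\equiv2^7+2^{21}+2^4,\qquad B(2^7)\equiv3\cdot2^7-3\cdot2^{21}.$$

One integer multiplication gives

$$3\,(2^{14}+2^{28}+2^{11}-2^{28}-2^{42}-2^{25})\equiv3\cdot2^{14}-3\cdot2^{25}.$$

The terms $2^{11}$ and $2^{42}$ cancel because the string is circular. Two more multiplications, using $\partial(AB)=(\partial A)B+A(\partial B)$, give

$$\partial(AB)(2^7)\equiv6\cdot2^{14}-24\cdot2^{25}.$$

These two residues play the role of the two delay chains of [2]. The decoder inspects short windows of both and meets three situations.

- **Zero-ton:** No term is near the window, and nothing is read.
- **Singleton:** One term is near the window. At bit $14$ the readings are $(3,6)$, and their ratio gives the exponent $2$. At bit $25$ they are $(-3,-24)$, giving the exponent $8$. Each exponent is checked against its position, as in $7\cdot8\equiv25\pmod{31}$.
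- **Multi-ton:** Several terms are near the window. The decoder may then output a false term.

All decoded terms are subtracted, and the process repeats with a smaller prime. False terms join the residual and are removed in later rounds. The actual algorithm uses wider gaps than this example does.

## VI. Reading a single term from a window of bits

Fix $p\ge6b$ and $\sigma\in\mathbb Z_p$, and put $P=2^p-1$. The *position* of an exponent $e$ is

$$h(e)=\sigma e\bmod p.$$

Since $2^p\equiv1\pmod P$, we have $F(2^\sigma)\equiv\sum_ec_e2^{h(e)}\pmod P$.

Let $S$ be a residue modulo $P$, and let $a\in\mathbb Z_p$ be an *anchor*. Let $S_a\in[0,P)$ represent $2^{-a}S$. This is a rotation of the $p$-bit string of $S$. Round $2^{4b}S_a/P$ to the nearest integer and reduce it modulo $2^{4b}$ into $[-2^{4b-1},2^{4b-1})$. We call the result the *window* $W_a(S)$.

The binary expansion of $S_a/P$ repeats the string of $S_a$ periodically. Hence $W_a(S)$ depends only on the $4b+1$ bits of $S$ that lie circularly below position $a$, and it can be computed in constant time.

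The *depth* $g_a(e)\in\{1,\dots,p\}$ is defined by $g_a(e)\equiv a-h(e)\pmod p$.

**Lemma VI.1.** Let $\|F\|_1\le2^{b-2}$. Let $c$ be the coefficient of $X^e$ in $F$, possibly zero, and suppose that every other term of $F$ has depth greater than $5b$ at $a$. Put $g=g_a(e)$ and $W=W_a(F(2^\sigma))$.

1. If $g\le b$, then $2^{3b}$ divides $W$.
2. If $b<g\le4b$, then $W=c\,2^{4b-g}$.
3. If $g>4b$, then $|W|<2^b$.

Moreover, $W=0$ if $c=0$.

*Proof.* See Appendix A.

In the middle case the reading is exact, despite carries and borrows from the rest of the string. The two outer cases let the decoder reject a term that is only partly visible.

## VII. Front-end architecture

### A. Moduli and observations

A *stage of size* $m$, where $6\le m\le2^{O(b)}$, chooses a uniformly random prime $p\in(mb,2mb]$ and a uniformly random $\sigma\in\mathbb Z_p$. Residues modulo $P$ then have at most $2m$ digits.

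**Lemma VII.1.** Given $p$ and $\sigma$, and a polynomial $F$ whose degree and $\|F\|_1$ are at most $2^{O(b)}$, the residue $F(2^\sigma)\bmod P$ can be computed in time $O(\|F\|_0+m)$. A multiplication modulo $P$ takes time $O(\mathsf M(m))$.

*Proof.* See Appendix B.

Let $f$ be the unknown polynomial, of degree less than $n$ and height at most $H$. The decoder maintains an estimate $G$ obeying the same two bounds. The residual $E=f-G$ therefore always satisfies

$$\|E\|_1\le2nH\le2^{b-2},\qquad \|\partial E\|_1\le2n^2H\le2^{b-2}.\tag{1}$$

The stage observes

$$S=E(2^\sigma)\bmod P,\qquad S'=(\partial E)(2^\sigma)\bmod P.$$

For $f=AB$, these cost six applications of Lemma VII.1, three modular multiplications and $O(m)$ further work.

### B. Bins and collisions

For $0\le j<\lceil p/b\rceil$, bin $j$ has anchor $a_j=(j+3)b\bmod p$. Its *members* are the terms of $E$ of depth at most $5b$ at $a_j$. A bin is a zero-ton, singleton or multi-ton if it has zero, one or at least two members.

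The *home bin* of an exponent $e$ is $j=\lfloor h(e)/b\rfloor$. There its depth is

$$g_{a_j}(e)=(j+3)b-h(e)\in(2b,3b].\tag{2}$$

A term of $E$ is *crowded* if another term of $E$ has its position at circular distance less than $5b$.

**Lemma VII.2.** Let $E$ have $s$ terms, and let $\kappa$ be the number of crowded terms in a stage of size $m$. Then $\mathbb E\,\kappa\le11s^2/m$. There are at most $3\kappa$ multi-ton bins, and the home bin of every uncrowded term is a singleton.

*Proof.* See Appendix B.

The bound has no logarithmic factor, although the stage occupies only $O(m)$ words. This is the source of the speedup.

## VIII. Back-end peeling algorithm

### A. Processing one bin

**Algorithm 1 (singleton estimator for bin $j$).**

1. Read $W=W_{a_j}(S)$ and $W'=W_{a_j}(S')$.
2. Reject unless $0<|W|<2^{3b}$ and $e=W'/W$ is an integer in $[0,n)$.
3. Reject unless $j$ is the home bin of $e$.
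4. Put $c=W/2^{\,b+h(e)-jb}$. Return $cX^e$ if $c$ is an integer, and reject otherwise.

**Proposition VIII.1.** Algorithm 1 takes constant time and rejects every zero-ton. On a singleton, it returns the member exactly if the bin is that member's home bin, and rejects otherwise.

*Proof.* See Appendix C.

### B. Peeling

**Algorithm 2 (decoder with sparsity bound $T$).** Set $G=0$ and $I=\lceil\log_2\log_2(4T)\rceil$. For $i=0,\dots,I-1$:

1. Draw a fresh stage of size $m_i=\lceil2^{13-i}T\rceil$, and compute $S,S'$ for $E=f-G$.
2. Run Algorithm 1 on every bin.
3. Add each returned term to $G$, unless this would make the height of $G$ exceed $H$.

Return $G$.

**Proposition VIII.2.** Let $b\le T\le2^{O(b)}$. Algorithm 2 always returns a polynomial with $O(T)$ terms, degree less than $n$ and height at most $H$. If $\|f\|_0\le T$, it returns $f$ with probability at least $7/8$. Apart from the evaluations of $f$ and $\partial f$, its expected running time is $O(T\log\log T)$.

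*Proof.* See Appendix D.

### C. Unknown sparsity

We find $t$ by doubling, with the help of the following test.

**Lemma VIII.3.** Let $b\le T\le2^{O(b)}$. Suppose $A$, $B$ and $G$ have $O(T)$ terms each, and $G$ has degree less than $n$ and height at most $H$. There is a test with expected time $O(T)$ that always accepts if $G=AB$, and otherwise accepts with probability $O(T^{-3})$.

*Proof.* See Appendix E.

**Algorithm 3 (convolution).** Start with $T=T_0=\max\{\|A\|_0,\|B\|_0,b,C_0\}$, where $C_0$ is a sufficiently large absolute constant. Repeat:

1. Run Algorithm 2 on $f=AB$ to obtain $G$.
2. If the test of Lemma VIII.3 accepts, output $G$ and stop.
3. If $T<n$, double $T$.

## Appendix A. Proof of Lemma VI.1

Let $S=F(2^\sigma)\bmod P$, and abbreviate $g_u=g_a(u)$. Since $2^{-a}2^{h(u)}\equiv2^{p-g_u}\pmod P$ and $2^p/P=1+1/P$, we have

$$\frac{2^{4b}S_a}{P}\equiv\Big(1+\frac1P\Big)\sum_uc_u2^{4b-g_u}\pmod{2^{4b}}.$$

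The terms with $u\ne e$ contribute at most $2\cdot2^{b-2}\cdot2^{-b-1}=1/4$ in absolute value. Also,

$$|c|\,2^{4b-g}/P\le2^{5b-3}/P<1/4,$$

because $p\ge6b$. Therefore

$$\frac{2^{4b}S_a}{P}\equiv c\,2^{4b-g}+\rho\pmod{2^{4b}},\qquad|\rho|<\tfrac12.$$

If $c=0$ or $g\le4b$, then $c\,2^{4b-g}$ is an integer, and $W$ is congruent to it modulo $2^{4b}$. This gives $W=0$ when $c=0$, and it gives part 1.

If $b<g\le4b$, this integer has absolute value at most $2^{b-2}2^{3b-1}<2^{4b-1}$, so it equals $W$. This is part 2.

If $g>4b$, then $|c\,2^{4b-g}+\rho|<2^{b-3}+1/2$. Rounding gives $|W|<2^b$, which is part 3. ∎

## Appendix B. Front-end bounds

**Proof of Lemma VII.1.** Treat the positive and negative coefficients separately. For each term, compute $h=h(e)$ and $j=\lfloor h/b\rfloor$, and add $|c_e|2^{h-jb}$ to accumulator $j$. There are at most $2m$ accumulators, each holding $O(b)$ bits.

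One carry pass produces an integer of $p+O(b)$ bits. It is reduced modulo $2^p-1$ by splitting it into $p$-bit blocks and adding them, in $O(m)$ time. The same reduction applies to the product of two residues. ∎

**Random primes.** We use the following bound of Rosser and Schoenfeld [17]: for $Q\ge21$, the interval $(Q,2Q]$ contains more than $3Q/(5\ln Q)$ primes.

A non-zero integer $z$ has at most $\ln|z|/\ln Q$ prime divisors larger than $Q$. Thus a uniformly random prime $p\in(Q,2Q]$ satisfies

$$\Pr[p\mid z]\le\frac{5\ln|z|}{3Q}\le\frac{2\log_2|z|}{Q}.\tag{3}$$

Such a prime can be drawn in expected time $(\log Q)^{O(1)}$, by rejection sampling with a deterministic primality test [18].

**Proof of Lemma VII.2.** Let $e\ne e'$ be exponents of $E$. Since $|e-e'|<n\le2^{b/2}$, equation (3) with $Q=mb$ gives

$$\Pr[p\mid e-e']\le1/m.$$

If $p\nmid e-e'$, then $\sigma(e-e')$ is uniform modulo $p$. The two positions are then at circular distance less than $5b$ with probability at most $10b/p<10/m$. Summing over ordered pairs gives $\mathbb E\,\kappa\le11s^2/m$.

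Two members of one bin are at circular distance less than $5b$, so every member of a multi-ton is crowded. By (2), each term is a member of its home bin. Hence the home bin of an uncrowded term is a singleton.

Finally, the anchors are a translate of $0,b,2b,\dots,(\lceil p/b\rceil-1)b$. A circular interval of $5b$ positions contains at most six of them, so a term is a member of at most six bins. Each multi-ton has at least two crowded members, and there are therefore at most $6\kappa/2$ multi-tons. ∎

## Appendix C. Proof of Proposition VIII.1

The algorithm performs a constant number of operations on $O(b)$-bit integers.

Every exponent of $\partial E$ is an exponent of $E$. By (1), Lemma VI.1 applies to both $E$ and $\partial E$ at the anchor of any zero-ton or singleton. In a zero-ton, $W=0$ and the bin is rejected.

Consider a singleton whose member $cX^e$ has depth $g$.

- If $g\le b$, then $2^{3b}\mid W$, so step 2 rejects.
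- If $g>4b$, then $|W|<2^b$. Steps 2–4 accept only a non-zero multiple of $2^b$, so the bin is rejected.
- If $b<g\le4b$, then $W=c\,2^{4b-g}$ and $W'=eW$. The ratio is the true exponent, so step 3 rejects if this is not its home bin.

It remains to consider the home bin. By (2), we are in the last case, and $4b-g=b+h(e)-jb<2b$. Hence $0<|W|<2^{3b}$, steps 2 and 3 pass, and step 4 returns $cX^e$. ∎

## Appendix D. Proof of Proposition VIII.2

**Invariants.** For $i<I$ we have $2^i<\log_2(4T)\le2T$, so $m_i\ge6$ and every stage is valid. Algorithm 1 returns only exponents below $n$, and step 3 of Algorithm 2 enforces the height bound. Thus (1) holds throughout.

Round $i$ has at most $2m_i$ bins, and $\sum_im_i=O(T)$. Hence $G$ always has $O(T)$ terms.

**One round.** An exponent can be returned only by its home bin, so it is returned at most once in a round.

By Lemma VII.2 and Proposition VIII.1, every uncrowded term of $E$ is returned exactly. Adding it to $G$ produces the corresponding coefficient of $f$, whose absolute value is at most $H$. The update is therefore performed, and the term disappears from the residual.

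Any exponent in the new residual either belonged to a crowded term or was returned by a multi-ton. There are at most $\kappa+3\kappa$ such exponents. Conditionally on the past, a residual with $s$ terms is thus replaced by a residual $E_{\rm new}$ with

$$\mathbb E\,\|E_{\rm new}\|_0\le\frac{44s^2}{m_i}.\tag{4}$$

**All rounds.** Suppose $\|f\|_0\le T$, and put

$$s_i=T\,2^{\,1-2^i-2i}.$$

Then $s_0=T$ and $s_i^2/s_{i+1}=8T/4^i$. Suppose the residual has at most $s_i$ terms before round $i$. By (4) and Markov's inequality, it has more than $s_{i+1}$ terms afterwards with probability at most

$$\frac{44\cdot8T/4^i}{2^{13-i}T}=\frac{352}{2^{13+i}}.$$

These probabilities sum to less than $704/8192<1/8$. If none of these failures occurs, the final residual has at most $s_I\le1/2$ terms, because $2^I\ge\log_2(4T)$. It is therefore zero.

**Time.** Store $G$ in a hash table with constant expected time per operation. Evaluating $G$ and $\partial G$, scanning the bins and updating $G$ cost $O(T)$ per round. Since $T\ge b$, drawing the prime costs $(\log T)^{O(1)}=O(T)$ in expectation. There are $O(\log\log T)$ rounds. ∎

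## Appendix E. Proof of Lemma VIII.3

Choose independent uniformly random primes

$$r\in(T^6,2T^6],\qquad q\in(T^9,2T^9],$$

and a uniformly random $x\in\mathbb F_q^*$. Let $\bar E$ be the remainder of $E=AB-G$ modulo $X^r-1$. The test accepts if $\bar E(x)=0$ in $\mathbb F_q$.

**Error probability.** The test always accepts if $E=0$. Otherwise, fix a term $cX^e$ of $E$.

There are $O(T^2)$ other terms. By (3), one of them has exponent congruent to $e$ modulo $r$ with probability $O(T^2b/T^6)=O(T^{-3})$. If this does not happen, $c$ is a coefficient of $\bar E$.

Since $|c|\le2H<2^b$, equation (3) gives $\Pr[q\mid c]\le2b/T^9$. If $q\nmid c$, then $\bar E$ is non-zero over $\mathbb F_q$ and has degree less than $2T^6$. It vanishes at $x$ with probability at most $2T^{-3}$. The total error is $O(T^{-3})$.

**Time.** Reduce all exponents modulo $r$. Write the resulting lists of terms of $A$, $B$ and $G$ as $(\alpha,i)$, $(\beta,l)$ and $(\gamma,u)$. Then

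$$\bar E(x)=\sum_{(\alpha,i)}\alpha x^i\Bigg(\sum_{\substack{(\beta,l)\\l<r-i}}\beta x^l+x^{-r}\sum_{\substack{(\beta,l)\\l\ge r-i}}\beta x^l\Bigg)-\sum_{(\gamma,u)}\gamma x^u.$$

Tabulate $x^{vT^j}$ for $0\le v<T$ and $0\le j\le6$, in $O(T)$ time. Every power $x^u$ with $0\le u<r$ is then a product of seven table entries. The value $x^{-r}$ costs $O(\log q)$ multiplications.

Sort the lists by reduced exponent, using radix sort in base $T$. Prefix sums over the list of $B$ and one merging scan now give all the inner sums. All numbers have $O(b)$ bits, so the expected time is $O(T)$. ∎

## Appendix F. Proofs of the main theorems

### Proof of Theorem III.1

**Cost of one trial.** Every value of $T$ in Algorithm 3 satisfies $b\le T\le2^{O(b)}$ and is at least $\|A\|_0$ and $\|B\|_0$.

By Lemma VII.1 and the product rule, evaluating $AB$ and $\partial(AB)$ in round $i$ costs $O(T+\mathsf M(m_i))$. The assumptions on $\mathsf M$ give

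$$\sum_i\mathsf M(m_i)\le\frac{\mathsf M(m_0)}{m_0}\sum_im_i=O(\mathsf M(T)).\tag{5}$$

By Proposition VIII.2 and Lemma VIII.3, a trial has expected cost $O(\Phi(T))$, conditionally on the past, where

$$\Phi(T)=\mathsf M(T)+T\log\log T.$$

For $T\ge C_0$, the ratio $\Phi(T)/T$ is nondecreasing and $\Phi(2T)\le4\Phi(T)$.

**Total cost.** Let $t^*=\max\{t,T_0\}=O(t+b)$. Since $t\le n$, the value of $T$ doubles until it is at least $t^*$. The trials before that point cost $O(\Phi(t^*))$ in total.

The first value $T\ge t^*$ is at most $2t^*$. From then on, each trial produces $AB$ and stops with probability at least $7/8$. The remaining expected cost is therefore

$$O\Big(\Phi(t^*)\sum_{j\ge0}(4/8)^j\Big)=O(\Phi(t^*)).$$

This proves the first assertion. With FFT multiplication, the cost is

$$O\big((t+b)\log(t+b)\big)+b^{O(1)}=O(t\log t+\mathrm{polylog}(N\Delta)),$$

which is the second assertion.

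**Error probability.** A wrong output requires a false acceptance in Lemma VIII.3. The trials with $T<n$ contribute a geometric sum bounded by $O(T_0^{-3})$. The expected number of trials with $T\ge n$ is at most $8/7$, so they also contribute $O(T_0^{-3})$.

For $C_0$ large enough, the total is at most $1/(10T_0^2)$. Finally, $t\le T_0^2$, because $\|AB\|_0\le\|A\|_0\|B\|_0$. The error probability is therefore at most $1/(10t)$. ∎

### Proof of Theorem III.3

Run Algorithm 2 once. In each round, execute the program modulo $P$, keeping the pair $\big(F(2^\sigma),(\partial F)(2^\sigma)\big)$ for every intermediate polynomial $F$.

The variable $X$ gives the pair $(2^\sigma,2^\sigma)$, and a constant $c$ gives $(c,0)$. Sums and differences are taken componentwise. Products use

$$(u,u')(v,v')=(uv,\;u'v+uv').$$

Round $i$ thus costs $O(L\,\mathsf M(m_i))$, whatever the sizes of the intermediate polynomials. Equation (5) and Proposition VIII.2 complete the proof. ∎
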